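# Finite element exterior calculus for all ℂ-elliptic complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which homogeneous constant-coefficient elliptic complexes have conforming finite element discretizations with local bounded commuting projections on general simplicial meshes. They are exactly those whose symbol is exact at every nonzero *complex* frequency. For every such complex, in every dimension, we give a polynomial finite element subcomplex with the correct cohomology and with one-layer $L^2$-bounded commuting projections. This covers the Stokes, Hessian, elasticity, divdiv, conformal Hessian and conformal deformation complexes in all dimensions. For a single operator $D$, we prove that the constraint $Du=0$ can be preserved by local piecewise polynomial approximation if and only if $D$ has constant rank over $\mathbb C$.

## 1. Introduction

### 1.1 Previous results

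Finite element exterior calculus replaces a complex of differential operators by a finite element subcomplex that has the same cohomology and bounded commuting projections [1]. For the de Rham complex this is available in every dimension, with local $L^2$-bounded projections [2, 3]. Other complexes, notably the Bernstein–Gelfand–Gelfand (BGG) complexes [4, 5], have been treated case by case.

* On simplicial meshes in dimensions two and three, there are conforming Stokes complexes [6, 7, 8] and Hessian, elasticity and divdiv complexes (see [9] and its references).
* In dimension three, Hu, Lin and Shi [10] discretized the conformal deformation complex. Guo, Hu and Lin [11] discretized the conformal Hessian complex, which governs the linearized Einstein–Bianchi system. Huang [12] obtained families of both.
* In arbitrary dimension there are scalar $C^r$ elements [13], local smooth de Rham sequences on Alfeld splits [14], and tensor-product BGG complexes on cubical meshes [15].
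* Hu, Liang and Lin [16] obtain the cohomology and local bounded projections of a *given* finite element complex. They assume that its bubble complexes are exact and, for the projections, that mesh patches are contractible.

To my knowledge, there was no existence theorem for general BGG complexes on simplicial meshes, and no criterion deciding which complexes can be discretized. Christiansen and Hu [17] asked whether there could be "master finite elements for the Spencer sequences, from which all specific examples could be deduced by diagram chases". We carry out such a deduction for homogeneous constant-coefficient complexes, and prove that its hypothesis is necessary.

### 1.2 Setting

Let $n\ge2$. A *weighted space* is a finite-dimensional Euclidean space $V=\bigoplus_{w\ge0}V_w$, graded by integers. The components of a $V$-valued field $u$ are written $u_w$. A constant-coefficient operator $\sum A_\alpha\partial^\alpha$ between weighted spaces is *homogeneous* if each $A_\alpha$ raises the weight by exactly $|\alpha|$.

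A *complex* is a sum $V=\bigoplus_{k=0}^mV^k$ of weighted spaces with a homogeneous operator $D$ that raises $k$ by one and satisfies $D^2=0$. In the usual examples the complex is *pure*: each $V^k$ has a single weight $w_k$, and $D^k$ has order $w_{k+1}-w_k$.

The complex is **ℂ-elliptic** if the symbol sequence
$$0\to V^0_{\mathbb C}\xrightarrow{D(\xi)}\cdots\xrightarrow{D(\xi)}V^m_{\mathbb C}\to0$$
is exact for every $\xi\in\mathbb C^n\setminus\{0\}$.

Let $\mathcal P_j$ be the complex of polynomial fields of *total weight* $j$, meaning that each $u_w$ is homogeneous of degree $j-w$. Put $\mathcal P_{\le j}=\bigoplus_{i\le j}\mathcal P_i$. By Lemma 1 below, ℂ-ellipticity is equivalent to the existence of $N\ge0$ such that
$$\mathcal P_j\text{ is exact for all }j>N.\tag{1}$$
Let $\mathcal H^\bullet$ be the cohomology of $\mathcal P_{\le N}$. For a locally exact complex, $\mathcal H$ is just $\ker D^0$.

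For each integer $q$, the operator $D$ is bounded on
$$\mathbf H^q(U)=\bigoplus_wH^{q-w}(U)\otimes V_w .$$
Here $H^s(U)$ is the space of restrictions of $H^s(\mathbb R^n)$, with the quotient norm. Note that $L^2\subset\mathbf H^0$.

Fix integers $0\le q_0\le\dots\le q_m=q_{m+1}$, with $q_k$ at least as large as every weight of $V^k$. Define
$$\mathbf V^k=\{u\in\mathbf H^{q_k}(\Omega;V^k):Du\in\mathbf H^{q_{k+1}}(\Omega)\}.$$
For a pure complex and $q_k=w_k$, this is the usual space $H(D)=\{u\in L^2:Du\in L^2\}$. Larger $q_k$ give smoother complexes, such as Stokes complexes.

Throughout, $\Omega$ is a bounded Lipschitz polytope of any topology, and $\mathcal T$ is a conforming simplicial mesh of $\Omega$. *Cells* and *facets* are its simplices of dimension $n$ and $n-1$. A cell $T$ has diameter $h_T$, and $\omega_T$ is the union of the cells meeting $T$. Put
$$\|u\|_{h,\omega}^2=\sum_wh^{2w}\|u_w\|_{L^2(\omega)}^2.$$
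Constants depend only on the complex, the integer parameters, $\Omega$, and the shape regularity of $\mathcal T$.

### 1.3 Results

Choose integers $r_0,\dots,r_{n-2}$ and $p$ such that
$$\begin{gathered}r_{n-2}\ge N+n-2,\qquad r_{n-2}\ge2q_{k+1}-w-2\ \text{ whenever }V^k_w\ne0,\\ r_d\ge2r_{d+1}\quad(0\le d<n-2),\qquad p\ge\max(2r_0+1,q_m).\end{gathered}\tag{2}$$
Write $\mathcal P=\mathcal P_{\le p}$. Let $X^k$ consist of the fields $u\in\mathbf V^k$ such that

* $u|_T\in\mathcal P$ on every cell, that is, $\deg u_w|_T\le p-w$;
* on each simplex of dimension $d\le n-2$, the derivatives of $u_w$ of order at most $r_d-w$ are single-valued.

A negative order imposes no condition. On facets, only the continuity required by $\mathbf V^k$ is imposed.

**Theorem A.** *Let $(V,D)$ be ℂ-elliptic and assume (2). On every mesh the following hold.*

*(a) $X^\bullet$ is a subcomplex of $\mathbf V^\bullet$. Each $X^k$ is a finite element space, with shape functions $\mathcal P^k$ and unisolvent degrees of freedom attached to the simplices of $\mathcal T$.*

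*(b) The inclusion $X\subset\mathbf V$ induces an isomorphism on cohomology, and*
$$H^k(X)\cong\bigoplus_{i+j=k}H^i(\Omega;\mathbb R)\otimes\mathcal H^j .$$

*(c) There are projections $\Pi:\mathbf H^0(\Omega;V^k)\to X^k$ with $D\Pi=\Pi D$ and*
$$\|\Pi u\|_{h_T,T}\le C\|u\|_{h_T,\omega_T}\qquad(u\in L^2).\tag{3}$$
*For integers $q_k\le q\le p+1$ and $0\le l\le q-w$,*
$$|(u-\Pi u)_w|_{H^l(T)}\le Ch_T^{q-w-l}\sum_{w'}|u_{w'}|_{H^{q-w'}(\omega_T)}.\tag{4}$$

For a pure complex the weights cancel in (3), which is then the plain local $L^2$ bound.

To state the converse, define a *local approximation scheme* as follows. It assigns to every mesh of every Lipschitz polytope a linear map $\Pi$ from $L^2(\Omega;V)$ to piecewise polynomials of a fixed degree. The map reproduces constants and satisfies (3), where $\omega_T$ may be enlarged to the points of $\Omega$ within distance $Ch_T$ of $T$. It need not be a projection.

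**Theorem B.** *For an operator $D=\sum_{|\alpha|=s}D_\alpha\partial^\alpha$, the following are equivalent.*

1. *The rank of $D(\xi)$ is constant on $\mathbb C^n\setminus\{0\}$.*
2. *On all meshes there are finite element spaces $X\subset H(D)$ and $X'\subset L^2$, and local approximation schemes $\Pi,\Pi'$ projecting onto them, with $D\Pi=\Pi'D$ on $H(D)$.*
3. *There is a local approximation scheme such that $Du=0$ implies $D\Pi u=0$ in the sense of distributions.*

*Moreover, consider a complex whose symbol is exact for at least one $\xi\neq0$. It has local approximation schemes commuting with $D$ if and only if it is ℂ-elliptic.*

Condition 1 has been studied in analysis and algebra [18, 19].

### 1.4 Examples and consequences

By Lemma 1, the BGG complexes on $\mathbb R^n$ derived from de Rham complexes in [4, 5] are ℂ-elliptic. The table lists the least $r_{n-2}$ allowed by (2), with $q_k=w_k$ unless stated otherwise.

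| Complex | Weights $w_k$ | $N$ | $r_{n-2}$ |
|---|---|---|---|
| Stokes ($q_{n-1}=n$) | $0,1,\dots,n$ | 0 | $n$ |
| Hessian | $0,2,3,\dots,n+1$ | 1 | $n$ |
| Elasticity (Calabi) | $0,1,3,\dots,n+1$ | 1 | $\max(3,n)$ |
| Conformal Hessian, $n\ge3$ | $0,2,3,\dots,n,n+2$ | 2 | $n+2$ |
| Conformal deformation, $n=3$ | $0,1,4,5$ | 2 | $5$ |
| Conformal deformation, $n\ge4$ | $0,1,3,\dots,n-1,n+1,n+2$ | 2 | $n+1$ |

For $n=2$, the first two rows recover the Falk–Neilan and Argyris–Hu–Zhang complexes. For $n=4$, the table contains conforming complexes for the linearized Riemann and Weyl tensors.

**Corollary.** *Every $f\in DX^k$ equals $Du$ for some $u\in X^k$ with $\|u\|_{\mathbf V^k}\le C\|f\|_{\mathbf H^{q_{k+1}}}$.*

*Proof.* By (b), $\mathbf V$ has finite-dimensional cohomology, so $D$ has closed range. Take a bounded preimage of $f$ in $\mathbf V^k$ and apply $\Pi$. By (4) and commutativity, $\Pi$ is uniformly bounded on $\mathbf V^k$. ∎

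Thus the discrete Poincaré and inf-sup inequalities hold at every position of the complex. For pure complexes with $q_k=w_k$, Theorem A verifies the hypotheses of the stability and convergence theory of [1] for the Hodge Laplacian.

Theorem B also gives impossibility results. No local approximation scheme preserves the Cauchy–Riemann equations, or the linearized vacuum Einstein equations in four-dimensional spacetime, because their symbols drop rank.

Transverse-traceless tensors (symmetric, traceless and divergence-free) can be preserved exactly when $n\ge3$. Indeed, the transposed symbol is $v\mapsto\operatorname{dev}\operatorname{sym}(\xi v^T)$. It is injective for $n\ge3$, since a nonzero matrix of rank at most two is not a multiple of the identity. For $n=2$ it is injective for real $\xi\ne0$, but vanishes at $\xi=(1,i)$, $v=(1,-i)$.

**Scope.** The degrees in (2) are not optimized. For the three-dimensional conformal Hessian complex we need $p\ge21$, whereas the tailored construction [11] starts at degree 9. Essential boundary conditions and uniformity in $p$ are not treated.

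Below, a *quasi-isomorphism* is a chain map inducing an isomorphism on cohomology.

## 2. Reduction to the de Rham complex

The algebra in this section is a graded form of Spencer's construction [20]. We include the proofs.

**Lemma 1.** *A complex is ℂ-elliptic if and only if (1) holds for some $N$. In particular, it is ℂ-elliptic if its cohomology on smooth fields in a ball is finite-dimensional.*

*Proof.* Under the pairing $\langle f,u\rangle=f(\partial)u(0)$, the graded dual of $\bigoplus_j\mathcal P_j$ is $\mathbb R[\xi]\otimes V^*$ with differential $D(\xi)^T$. Its homology is a finitely generated graded module.

By the Nullstellensatz, this module is finite-dimensional if and only if the complexified complex is exact after localization at every $\xi\ne0$. A bounded complex of finite free modules over a local ring is exact if and only if its reduction to the residue field is exact. This proves the equivalence.

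If $f\in\mathcal P_j$ equals $Du$ for a smooth $u$ near $0$, then $f=Du^{(j)}$, where $u^{(j)}$ is the Taylor component of total weight $j$. So polynomial cohomology injects into smooth cohomology. ∎

In Sections 2–5 we assume that $(V,D)$ is ℂ-elliptic.

Regard elements of $\mathcal P_j$ as polynomials in an auxiliary variable $z$, and write $\Lambda^a=\Lambda^a(\mathbb R^n)^*$. Give $\Lambda^a\otimes\mathcal P_j^k$ degree $a+k$ and weight $a+j$. On fields in $x$ with values in these spaces, put
$$\nabla=d-S+(-1)^aD_z,\qquad d=\sum_i dx_i\wedge\partial_{x_i},\quad S=\sum_i dx_i\wedge\partial_{z_i}.$$
Then $\nabla$ is homogeneous and $\nabla^2=0$. The operators $S$ and $D_z$ have order zero in $x$. The first lowers $j$ by one, and the second preserves $j$. Hence $W=\Lambda^\bullet\otimes\mathcal P_{\le N}$, with $\nabla$, is a complex.

**Lemma 2.** *There are homogeneous chain maps $\mathsf a:(V,D)\to(W,\nabla)$ and $\mathsf b:(W,\nabla)\to(V,D)$, and a homogeneous operator $\mathsf h$, such that*
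$$1-\mathsf b\mathsf a=D\mathsf h+\mathsf hD.$$

*Proof.* We first prove a criterion: a homogeneous chain map whose symbol at $\xi=0$ is a quasi-isomorphism is a homotopy equivalence, with homogeneous inverse and homotopies.

Let $\Delta$ be the differential of its mapping cone. Since $\Delta(0)$ is exact and preserves weights, there is a weight-preserving $c$ of degree $-1$ with $\Delta(0)c+c\Delta(0)=1$. Then $\Delta c+c\Delta=1+\nu$, where $\nu$ commutes with $\Delta$ and strictly raises weights. So $\nu$ is nilpotent, and $c(1+\nu)^{-1}$ is a homogeneous contraction of the cone. Its blocks give the inverse and the homotopies.

Now choose $M\ge N+n$ larger than all weights of $V$. Let
$$W'=\bigoplus_{a+j\le M}\Lambda^a\otimes\mathcal P_j,$$
with the differential obtained from $\nabla$ by discarding terms of weight greater than $M$.

The formal Taylor series of $u(x+z)$ in $z$ is annihilated by $d-S$, and $D_z\,u(x+z)=(Du)(x+z)$. Its truncation is therefore a homogeneous chain map $V\to W'$. The symbol of this map at $0$ includes $V$ as the $0$-forms constant in $z$. The cokernel is exact for $S$, by the polynomial Poincaré lemma in each weight. Hence it is exact for $-S\pm D_z$.

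The inclusion $W\subset W'$ is also a chain map. Its cokernel is exact for $D_z$ by (1), and hence for $-S\pm D_z$. The criterion applies to both maps, so $V\simeq W'\simeq W$. ∎

For BGG complexes, operators of the following kind were constructed by Čap and Hu [21].

**Lemma 3.** *Let $U\subset B(0,\rho)$ be open and star-shaped with respect to the unit ball. There are a chain map $A$ with range in $\mathcal P_{\le N}$ and an operator $P$ such that*
$$1-A=DP+PD.$$
*Both are bounded on every $\mathbf H^q(U)$, with bounds depending only on $q$, $\rho$ and the complex. The inclusion $\mathcal P\subset\mathbf H^q(U)$ is a quasi-isomorphism.*

*Proof.* Fix $\theta\in C_c^\infty(B(0,1))$ of integral one. We use the regularized Poincaré operator $P_0$ of Costabel and McIntosh [22, §3]. It has these properties:

* it maps $H^s(U;\Lambda^a)$ boundedly to $H^{s+1}(U;\Lambda^{a-1})$ for every $s$;
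* it maps polynomials to polynomials, raising the degree by at most one;
* $dP_0+P_0d=1-\mathrm{av}$, where $\mathrm{av}\,u=\langle u,\theta\rangle$ on $0$-forms and $\mathrm{av}=0$ on other forms.

It commutes with restriction from $B(0,\rho)$ to $U$, so its bounds depend only on $s$ and $\rho$.

On $W$-valued fields, $P_0$ is bounded on $\mathbf H^q$ and anticommutes with $(-1)^aD_z$. Hence
$$\Theta:=1-\nabla P_0-P_0\nabla=\mathrm{av}+(SP_0+P_0S).$$
The bracket lowers $j$, so its $(N+1)$st power vanishes. Both summands preserve polynomials in $x$ of total weight at most $N$, and $\mathrm{av}$ takes values in that space. So $\Theta^{N+1}$ takes values there too. Homogeneous operators preserve total weight, so we may take
$$A=\mathsf b\,\Theta^{N+1}\mathsf a,\qquad P=\mathsf h+\mathsf bP_0(1+\Theta+\dots+\Theta^N)\mathsf a.$$

A closed $u\in\mathbf H^q(U)$ is cohomologous to $Au\in\mathcal P$. If $f\in\mathcal P$ equals $Du$, then $f=D(Au+Pf)$. This potential is a polynomial, and its components of total weight greater than $p$ can be discarded. ∎

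## 3. The finite elements

For each simplex $\sigma$ we define the subcomplex $N_\sigma\subset\mathcal P$ of polynomials with zero trace on $\sigma$. The quotients $\mathcal P/N_\sigma$ form a finite element system in the spirit of [17]. The key step is to prove that $N_\sigma$ is exact. This replaces the case-by-case analysis of bubble complexes.

Let $Q_b(\sigma)$ be the space of scalar polynomials of degree at most $p-b$ whose derivatives of order at most $r_{\dim\tau}-b$ vanish on every face $\tau\subseteq\sigma$ with $\dim\tau\le n-2$. Then $\partial_iQ_b\subset Q_{b+1}$.

* If $\dim\sigma\le n-2$, put $N_\sigma=\bigoplus_wQ_w(\sigma)\otimes V_w$.
* If $F$ is a facet, let $1_+$ be the indicator of a half-space bounded by its hyperplane. Let $N_F^k$ consist of those $u\in\bigoplus_wQ_w(F)\otimes V^k_w$ with
$$1_+u\in\mathbf H^{q_k}_{\rm loc},\qquad D(1_+u)\in\mathbf H^{q_{k+1}}_{\rm loc}.$$
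The choice of half-space does not matter.
* If $T$ is a cell, put $N_T=0$.

Clearly $N_\sigma\subset N_\tau$ when $\tau\subset\sigma$.

**Lemma 4.** *Each $N_\sigma$ is an exact subcomplex of $\mathcal P$. The dimension of $N_\sigma^k$ depends only on $k$ and $\dim\sigma$.*

*Proof. Case 1: $\dim\sigma\le n-2$.* The dimension statement follows from affine invariance of $Q_b$.

Homogeneous operators act on fields whose weight-$b$ components lie in $Q_b=Q_b(\sigma)$. By Lemma 2, it suffices to prove exactness of $\bigoplus_{a,\,j\le N}Q_{a+j}\otimes\Lambda^a\otimes\mathcal P_j$ under $\nabla$. Both $S$ and $D_z$ raise $k-j$, while $d$ preserves it. Filtering by $k-j$, we need only prove exactness of
$$0\to Q_j\otimes\Lambda^0\xrightarrow{d}Q_{j+1}\otimes\Lambda^1\xrightarrow{d}\cdots\xrightarrow{d}Q_{j+n}\otimes\Lambda^n\to0\tag{5}$$
for $0\le j\le N$.

Choose affine coordinates $(t,y)$ in which the affine hull of $\sigma$ is $\{y=0\}$. Let $E=\sum y_i\partial_{y_i}$. Each $y_i$ vanishes on all faces of $\sigma$, so $y_iQ_{b+1}\subset Q_b$. Thus the contraction $\iota_E$ acts on (5).

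The operator $d\iota_E+\iota_Ed$ multiplies a monomial form by its degree in $(y,dy)$. A nonzero $a$-form in its kernel therefore involves only $t$ and $dt$, so $a\le\dim\sigma$. But then
$$j+a\le N+n-2\le r_{\dim\sigma},$$
so its coefficients vanish on $\sigma$. As they depend only on $t$, they are zero.

Hence $d\iota_E+\iota_Ed$ is injective on the finite-dimensional complex (5). It is thus a null-homotopic automorphism, and (5) is exact.

*Case 2: $\sigma=F$ is a facet.* Use orthonormal coordinates $(t,y)$ with $y$ normal to $F$, and let $\mathbf n$ be the unit normal. Put $Y_a=y_+^a/a!$ for $a\ge0$, and $Y_a=\delta^{(-a-1)}(y)$ for $a<0$. Then $Y_a'=Y_{a-1}$. For an integer $s$, a finite sum $\sum f_a(t)Y_a$ with polynomial coefficients lies in $H^s_{\rm loc}$ exactly when $f_a=0$ for all $a<s$.

Define $Q'_b$ as $Q_b(F)$, but for polynomials in $t$ alone. Then $\sum f_a(t)y^a/a!$ lies in $Q_w(F)$ exactly when $f_a\in Q'_{w+a}$ for all $a$. Consider the spaces of distributions
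$$\mathcal N_q=\bigoplus_{q\le b\le p}\ \bigoplus_wQ'_b\,Y_{b-w}\otimes V_w.$$
The purely normal part of $D$ preserves $b$, and every term containing a tangential derivative raises $b$. So $\mathcal N_q$ is a complex, and
$$\mathcal N_b/\mathcal N_{b+1}\cong Q'_b\otimes(V,D(\mathbf n)).$$
These quotients are exact by ellipticity. Hence every $\mathcal N_q$ is exact.

Multiplication by $1_+$ identifies $N_F^k$ with $\{u\in\mathcal N^k_{q_k}:Du\in\mathcal N_{q_{k+1}}\}$. For $u\in N_F^k$, the distribution $D(1_+u)$ is a function, so it equals $1_+Du$. Therefore $N_F$ is a subcomplex of $\mathcal P$.

Write $Z^k$ for closed elements of degree $k$. Since $\mathcal N_{q_{k+1}}$ is exact and contained in $\mathcal N_{q_k}$, the sequence
$$0\to Z^k(\mathcal N_{q_k})\to N_F^k\xrightarrow{D}Z^{k+1}(\mathcal N_{q_{k+1}})\to0$$
is exact for every $k$. Together with $Z^0(\mathcal N_{q_0})=0$, this proves that $N_F$ is exact. The dimensions of the outer terms are alternating sums of the numbers $\dim\mathcal N_q^i$, which do not depend on $F$. ∎

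For a simplicial subcomplex $L\subset\mathcal T$, let $X(L)$ be the complex of compatible families
$$(u_\sigma)_{\sigma\in L},\qquad u_\sigma\in\mathcal P/N_\sigma,\qquad u_\sigma\equiv u_\tau\pmod{N_\tau}\ \text{ for }\tau\subset\sigma.$$

We now define the degrees of freedom. For each $\sigma$, let $h_\sigma$ be the diameter of some cell containing it. Equip $\mathcal P$ with the norm $\|\cdot\|_{h_\sigma,B}$, where $B$ is the ball of radius $h_\sigma$ about the barycenter of $\sigma$. Put
$$M_\sigma=\bigcap_{\tau\subsetneq\sigma}N_\tau,\qquad B_\sigma=M_\sigma\cap N_\sigma^\perp,$$
with $M_\sigma=\mathcal P$ for a vertex. Let $\ell_\sigma$ be the orthogonal projection onto $B_\sigma$. It vanishes on $N_\sigma$, so it depends only on the trace on $\sigma$.

**Lemma 5 (unisolvence).** *For every $L$, the map $(\ell_\sigma)_{\sigma\in L}:X(L)\to\bigoplus_{\sigma\in L}B_\sigma$ is bijective.*

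*Proof.* We first show that $\mathcal P\to X(\partial\sigma)$ is onto. The argument is the lattice argument behind [13] and [8, Appendix].

Fix a cell $T\supseteq\sigma$ and one scalar component in $V^k_w$. Put
$$s_d=r_d-w\quad(d\le n-2),\qquad s_{n-1}=q_{k+1}-w-1.$$
By (2), $s_d\ge2s_{d+1}$ and $p-w>2s_0$.

Expand polynomials in the barycentric monomials $\lambda^\gamma$ of $T$, with $|\gamma|=p-w$. For a proper face $\tau$, put
$$d_\tau(\gamma)=\sum_{i\notin\tau}\gamma_i,\qquad\Delta_\tau=\{\gamma:d_\tau(\gamma)\le s_{\dim\tau}\},\qquad\Delta_\emptyset=\emptyset.$$
The derivatives of order at most $s_{\dim\tau}$ vanish on $\tau$ exactly when the coefficients indexed by $\Delta_\tau$ vanish.

We claim that $\Delta_\tau\cap\Delta_{\tau'}\subset\Delta_{\tau\cap\tau'}$. This is trivial for nested faces. Otherwise take $\gamma$ in the intersection, so that $s_{\dim\tau},s_{\dim\tau'}\ge0$. If the faces were disjoint, then
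$$p-w\le d_\tau(\gamma)+d_{\tau'}(\gamma)\le2s_0,$$
a contradiction. So $\tau\cap\tau'$ is a proper face of both, and
$$d_{\tau\cap\tau'}(\gamma)\le d_\tau(\gamma)+d_{\tau'}(\gamma)\le s_{\dim(\tau\cap\tau')}.$$
This proves the claim. Consequently the sets $I_\tau=\bigcup_{\eta\subseteq\tau}\Delta_\eta$ satisfy $I_\tau\cap I_{\tau'}=I_{\tau\cap\tau'}$.

Take polynomial representatives $u_\tau$ of a family in $X(\partial\sigma)$. Two distinct proper faces of $T$ meet in dimension at most $n-2$. So compatibility implies that the coefficients of $u_\tau$ and $u_{\tau'}$ agree on $I_{\tau\cap\tau'}$. There is therefore one polynomial $u$ with the same coefficients as $u_\tau$ on $I_\tau$, for every $\tau\subsetneq\sigma$.

Doing this for all components gives $u-u_\tau\in N_\tau$. For a facet, this holds because the choice of $s_{n-1}$ gives $1_+(u-u_\tau)\in\mathbf H^{q_{k+1}}_{\rm loc}$. Surjectivity follows.

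For a maximal simplex $\sigma$ of $L$, we thus have an exact sequence
$$0\to M_\sigma/N_\sigma\to X(L)\to X(L\setminus\{\sigma\})\to0.$$
Since $\ell_\sigma$ maps $M_\sigma/N_\sigma$ isomorphically onto $B_\sigma$, induction completes the proof. ∎

In particular, all restriction maps $X(L)\to X(L')$ are onto. Let $\operatorname{St}\tau$ be the closed star of $\tau$, consisting of the cells containing $\tau$ and all their faces.

**Lemma 6.** *The map $\mathcal P\to X(\operatorname{St}\tau)$ is a quasi-isomorphism.*

*Proof.* We prove this for any union $L$ of closed simplices that all contain $\tau$, by induction on their number. For one simplex $\sigma$ we have $X(L)=\mathcal P/N_\sigma$, and Lemma 4 applies.

Otherwise write $L=L_1\cup L_2$, with $L_2$ a single closed simplex. Both $L_1$ and $L_1\cap L_2$ are unions of fewer closed simplices containing $\tau$. By Lemma 5,
$$0\to X(L)\to X(L_1)\oplus X(L_2)\to X(L_1\cap L_2)\to0$$
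is exact. Compare it with $0\to\mathcal P\to\mathcal P\oplus\mathcal P\to\mathcal P\to0$ and apply the five lemma. ∎

**Lemma 7 (conformity).** *We have $X(\mathcal T)=X$. On this space the distributional $D$ equals the cellwise operator $D_{\rm pw}$.*

*Proof.* An element of $X(\mathcal T)$ is a piecewise polynomial with $u_T-u_{T'}\in N_{T\cap T'}$ whenever two cells meet. Elements of $X$ have this property by definition.

Conversely, let $u\in X^k(\mathcal T)$ and put $g=Du-D_{\rm pw}u$. The facet conditions show that $g$ is supported in the $(n-2)$-skeleton. Suppose it is supported in the $d$-skeleton, where $d\le n-2$.

Work near a point of $\Omega$ in the relative interior of a $d$-simplex $\tau$. Subtracting one of the polynomials $u_T$, with $T\supset\tau$, does not change $g$. We may thus assume $|u_w|\le C\varepsilon^{r_d-w+1}$ within distance $\varepsilon$ of $\tau$.

Let $\chi_\varepsilon$ be a cutoff at scale $\varepsilon$ in the normal variables, equal to one near $\tau$. For a test function $\phi$ with values in $V^{k+1}_{w'}$,
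$$\langle g,\phi\rangle=\langle g,\chi_\varepsilon\phi\rangle=O(\varepsilon^{r_d+1-w'}\varepsilon^{n-d})+O(\varepsilon^{n-d}).$$
By (2), $r_d\ge q_{k+1}-2\ge w'-2$, so the right side tends to zero. Descending induction on $d$ gives $g=0$.

Finally, each $u_w$ is $C^{q_k-w-1}$ across facets, so $u\in\mathbf H^{q_k}$. The same reasoning applies to $Du\in X^{k+1}(\mathcal T)$. Hence $u\in\mathbf V^k$. ∎

Lemmas 5 and 7 prove Theorem A(a).

## 4. Cohomology

Let $\lambda_v$ be the hat function of a vertex $v$. Define the open stars
$$U_\tau=\{x\in\Omega:\lambda_v(x)>0\text{ for all vertices }v\in\tau\}.$$

**Lemma 8.** *Each $U_\tau$ is star-shaped with respect to a ball of radius at least $ch_\tau$.*

*Proof.* Put the origin at the barycenter of $\tau$. Near it, $\Omega$ coincides with an open cone $\mathcal C$, which is $\mathbb R^n$ or a Lipschitz epigraph. Only finitely many cones occur for a given $\Omega$. So there are a unit vector $e$ and a constant $c_0=c_0(\Omega)\in(0,1)$ such that $\overline{\mathcal C}+B(e,c_0)\subset\mathcal C$.

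For $v\in\tau$, extend $\lambda_v$ from a neighborhood of $0$ affinely along rays. Then
$$U_\tau=\{x\in\mathcal C:\lambda_v(x)>0\text{ for }v\in\tau\},\qquad\lambda_v(0)\ge\tfrac1{n+1},\qquad|\nabla\lambda_v|\le C/h_\tau.$$
Take $x\in U_\tau$, $a\in\varepsilon h_\tau B(e,c_0)$ and $0\le t\le1$. The segment from $tx$ to $tx+(1-t)a$ lies in $\overline{\mathcal C}$ and ends in $\mathcal C$. Hence
$$\lambda_v(tx+(1-t)a)\ge t\lambda_v(x)+(1-t)\big(\tfrac1{n+1}-2C\varepsilon\big).$$
This is positive for a fixed small $\varepsilon$. ∎

We use Čech double complexes, as Falk and Winther [2] did for the de Rham complex. For $0\le j\le n$ and $q\ge0$, put
$$C^j=\bigoplus_{\dim\tau=j}\mathcal P,\qquad\mathcal Y^j=\bigoplus_{\dim\tau=j}X(\operatorname{St}\tau),\qquad\mathcal E_q^j=\bigoplus_{\dim\tau=j}\mathbf H^q(U_\tau).$$
Cochains are alternating in the vertices, and $\delta$ is the alternating sum of restrictions. The total differential is $\mathbf D=\delta+(-1)^jD$. Let $\iota$ restrict a global field to the vertex stars.

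The row $0\to\mathbf H^q(\Omega)\xrightarrow{\iota}\mathcal E_q^0\xrightarrow{\delta}\mathcal E^1_q\to\cdots$ is exact. To see this, take a smooth partition of unity $(\chi_v)$ on $\overline\Omega$ with $\operatorname{supp}\chi_v\cap\overline\Omega\subset\{\lambda_v>0\}$. The usual map $e\mapsto(\sum_v\chi_ve_{v\tau})_\tau$ is a contraction.

The row $0\to X\xrightarrow{\iota}\mathcal Y^0\xrightarrow{\delta}\mathcal Y^1\to\cdots$ is also exact. Indeed, $\sigma\in\operatorname{St}\tau$ is equivalent to $\tau\in\operatorname{St}\sigma$. So Lemma 5 identifies $(\mathcal Y,\delta)$ with the direct sum, over $\sigma$, of the $B_\sigma$-valued simplicial cochain complexes of $\operatorname{St}\sigma$. Each $\operatorname{St}\sigma$ is a cone with apex any chosen vertex $v(\sigma)\in\sigma$.

The cone contractions define $\kappa:\mathcal Y^j\to\mathcal Y^{j-1}$, for $j\ge1$, by
$$\ell_\sigma\big((\kappa y)_\tau\big)=\ell_\sigma\big(y_{v(\sigma)\tau}\big),\qquad\sigma\in\operatorname{St}\tau.\tag{6}$$
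We have $\delta\kappa+\kappa\delta=1$ on $\mathcal Y^j$ for $j\ge1$, and $\ker\delta=\iota X$ on $\mathcal Y^0$.

*Proof of Theorem A(b).* Exactness of the rows shows that $X\to\mathcal Y$ and $\mathbf H^q(\Omega)\to\mathcal E_q$ are quasi-isomorphisms into the total complexes.

By Lemmas 3, 6 and 8, the inclusions $C\to\mathcal Y$ and $C\to\mathcal E_q$ are quasi-isomorphisms for each $j$, and hence of total complexes. All these maps are compatible with the inclusions into $\mathcal E_0$. It follows that
$$X\to\mathbf H^0(\Omega)\quad\text{and}\quad\mathbf H^q(\Omega)\to\mathbf H^0(\Omega)$$
are quasi-isomorphisms. By the Künneth formula, the common cohomology is $H(C)=H(\Omega;\mathbb R)\otimes\mathcal H$.

It remains to show that $\mathbf V\to\mathbf H^0(\Omega)$ is a quasi-isomorphism. Every class of degree $k$ has a closed representative in $\mathbf H^{q_k}$, and that representative lies in $\mathbf V^k$. If $u\in\mathbf V^k$ is exact in $\mathbf H^0$, then $u=Dv$ with $v\in\mathbf H^{q_k}$, and this $v$ lies in $\mathbf V^{k-1}$. ∎

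## 5. Commuting projections

We prove Theorem A(c) in four steps. The weighted dilation $u_w(x)\mapsto h^wu_w(x_0+hx)$ commutes with $D$. On each star we use it to make the ball of Lemma 8 the unit ball. All local norms below refer to this scaling.

**Step 1: uniform finite-dimensional bounds.** By shape regularity, stars have finitely many combinatorial types. For each type, the scaled vertex positions and the numbers $h_\sigma$ lie in a compact set of configurations in which every cell is nondegenerate. Lemmas 4–6 hold throughout this set, because their proofs use only the abstract simplicial complex and the nondegeneracy of each cell.

Each $N_\sigma$ is locally the kernel of a continuous family of matrices, and has constant dimension by Lemma 4. So it varies continuously with the configuration. Since $\dim M_\sigma=\dim\mathcal P-\dim X(\partial\sigma)$, Lemma 5 and induction show that $M_\sigma$, $B_\sigma$ and $X(L)$ have constant dimension in each degree. They therefore vary continuously too.

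By Lemma 6, the cohomology of $X(\operatorname{St}\tau)$ has constant dimension in each degree, so $D$ has constant rank there. Compactness now gives uniform $L^2$ bounds for

* the isomorphisms of Lemma 5 on cells and stars, and their inverses;
* the Moore–Penrose inverse $D^+$ of $D$ on $X(\operatorname{St}\tau)$.

**Step 2: a retraction on each star.** Write $X_\tau=X(\operatorname{St}\tau)\subset\mathbf H^0(U_\tau)$, and take $A,P$ from Lemma 3.

By Lemmas 3 and 6, the inclusion $X_\tau\subset\mathbf H^0(U_\tau)$ is a quasi-isomorphism. Therefore the chain map $f=(1-A)|_{X_\tau}$ induces zero on $H(X_\tau)$.

Let $e=1-DD^+-D^+D$ be the harmonic projection of $X_\tau$. Then $efe=0$, $eD=0$ and $De=0$. Hence $K=D^+f+efD^+$ satisfies
$$DK+KD=(1-e)f+efD^+D=f.$$

Let $\psi$ be the sum, over the cells of the star, of affine copies of a fixed nonzero, nonnegative smooth bump supported inside the reference simplex. Define $R:\mathbf H^0(U_\tau)\to X_\tau$ by
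$$\int\psi\,Ru\cdot v=\langle u,\psi v\rangle\qquad\text{for all }v\in X_\tau.$$
Each $\psi v$ is smooth and compactly supported in $U_\tau$. By norm equivalence for polynomials on each cell, $R$ is a projection and is uniformly bounded from $\mathbf H^0$ to $L^2$. In particular, these two norms are uniformly equivalent on $X_\tau$.

Set
$$\pi=A+DKR+KRD,\qquad G=(P-KR)(1-\pi).$$
The map $\pi$ is a chain map into $X_\tau$, and it equals $A+f=1$ on $X_\tau$. Also $1-\pi=D(P-KR)+(P-KR)D$. Multiplying on the right by the idempotent chain map $1-\pi$ gives
$$1-\pi=DG+GD,\qquad G|_{X_\tau}=0.\tag{7}$$
Both $\pi$ and $G$ are uniformly bounded on $\mathbf H^0(U_\tau)$.

**Step 3: gluing.** Let $\pi$ and $G'=(-1)^jG$ act componentwise on $\mathcal E_0^j$. By (7), the chain map
$$\Phi=1-\mathbf DG'-G'\mathbf D=\pi-\delta G'-G'\delta$$
is the identity on $\mathcal Y$, and it maps $\mathcal E_0^j$ into $\mathcal Y^j+\mathcal E_0^{j+1}$. Thus $\Phi^{n+1}$ projects $\mathcal E_0$ onto $\mathcal Y$.

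Extend $\kappa$ by zero on $\mathcal Y^0$. The chain map
$$\Psi=1-\mathbf D\kappa-\kappa\mathbf D$$
sends $\mathcal Y^j$ into $\mathcal Y^{j-1}$ for $j\ge1$. On $\mathcal Y^0$ it equals $1-\kappa\delta$, which is a projection onto $\iota X$. Thus $\Psi^{n+1}$ projects $\mathcal Y$ onto $\iota X$.

Both maps preserve total degree. Hence
$$\Pi=\iota^{-1}\,\Psi^{n+1}\,\Phi^{n+1}\,\iota$$
is a degree-preserving projection of $\mathbf H^0(\Omega)$ onto $X$ that commutes with $D$.

**Step 4: locality and estimates.** Fix a cell $T$. The components of $\Phi y$ indexed by faces of $T$ depend only on the components of $y$ indexed by faces of $T$.

The same holds for $\Psi$, once all components are restricted to $T$. For $\delta$ and $D$ this is clear. For $\kappa$ it follows from (6), because $v(\sigma)\tau\subseteq T$ whenever $\sigma,\tau\subseteq T$.

These local maps are uniformly bounded by Steps 1 and 2, and the scalings of the stars involved are comparable. So $\Pi u|_T$ is determined and bounded by the restrictions of $u$ to $U_v$, $v\in T$. This is (3).

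The patch $\omega_T$ is a union of $n+1$ uniformly star-shaped sets that overlap in $T$. Apply (3) to $u$ minus its Bramble–Hilbert polynomial on $\omega_T$ [23], which $\Pi$ reproduces. Inverse inequalities then give (4). Theorem A is proved. ∎

## 6. Proof of Theorem B

### Sufficiency: 1 ⇒ 2

By Hilbert's syzygy theorem, the kernel of the polynomial matrix $D(\xi)$ has a finite graded free resolution over $\mathbb R[\xi]$. This extends $D$ to the left by finitely many homogeneous operators.

Complexify and localize at $\xi^0\ne0$. Since the rank is constant near $\xi^0$, invertible row and column operations over the local ring reduce $D$ to $\operatorname{diag}(I,0)$. Its cokernel is therefore free. So the localized resolution splits, and it remains exact after evaluation at $\xi^0$.

Apply the same construction to $D(\xi)^T$ and transpose the result. This extends $D$ to the right. The resulting complex is ℂ-elliptic.

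After a common shift, all weights are nonnegative. Say $D$ acts from position $k$, of weight $w$, to position $k+1$, of weight $w+s$. The weights to the left are at most $w$. We may thus take $q_i=w$ for $i\le k$, $q_{k+1}=w+s$, and the later $q_i$ sufficiently large. Then $\mathbf V^k=H(D)$, and Theorem A gives statement 2.

The implication 2 ⇒ 3 is immediate.

### Necessity: 3 ⇒ 1

We prove this for any homogeneous operator between weighted spaces. Fix $\xi^0\in\mathbb C^n\setminus\{0\}$. We show that $D(\xi^0)$ has the maximal rank attained by the symbol.

One of $\operatorname{Re}\xi^0$ and $\operatorname{Im}\xi^0$ is nonzero. Choose orthonormal coordinates in which its entries are rationally independent. Then
$$\gamma\cdot\xi^0\ne0\qquad\text{for all }\gamma\in\mathbb Z^n\setminus\{0\}.\tag{8}$$
Apply the scheme to uniform Kuhn triangulations of a coordinate cube, and extend it complex-linearly. After weighted dilation we obtain maps $\Pi_L$ on $[-2L,2L]^n$, with a fixed $\mathbb Z^n$-periodic mesh. Their locality radii and local $L^2$ bounds are independent of $L$.

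*Discrete Bloch solutions.* Let $\mathcal Q$ be the finite-dimensional space of complex piecewise polynomial fields, of the degree of the scheme, on the unit cube. For $z\in(\mathbb C\setminus\{0\})^n$, extend $u\in\mathcal Q$ to $\mathbb R^n$ by $u^z(x+\gamma)=z^\gamma u(x)$. Put
$$Z(z)=\{u\in\mathcal Q:Du^z=0\},\qquad J_\xi u=\int_{[0,1]^n}e^{-\xi\cdot x}u(x)\,dx.$$
Write $e^\xi=(e^{\xi_1},\dots,e^{\xi_n})$. We claim that, for all sufficiently small $\xi\in\mathbb C^n$,
$$J_\xi Z(e^\xi)=\ker D(\xi).\tag{9}$$

If $u\in Z(e^\xi)$, then $e^{-\xi\cdot x}u^{e^\xi}$ is periodic and is annihilated by $D(\partial+\xi)$. Taking its zeroth Fourier coefficient gives $D(\xi)J_\xi u=0$.

Conversely, let $v\in\ker D(\xi)$ with $|\xi|\le1$. Put $\Gamma_L=\mathbb Z^n\cap[-L,L]^n$ and
$$u_L=\frac1{|\Gamma_L|}\sum_{\gamma\in\Gamma_L}e^{-\xi\cdot\gamma}\,\big(\Pi_L(e^{\xi\cdot x}v)\big)(\cdot+\gamma).$$
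On $(-L,L)^n$ this is a piecewise polynomial solution of $Du_L=0$.

The map $\Pi_L$ is locally bounded and reproduces constants. So on each fixed bounded set $O$, and for large $L$, every term of the average differs from $v$ by at most $C_O|\xi||v|$ in $L^2(O)$. A subsequence of $u_L$ therefore converges locally to a piecewise polynomial solution $u$.

A fixed lattice translation changes only $O(L^{n-1})$ elements of $\Gamma_L$. Hence $u(x+\gamma)=e^{\xi\cdot\gamma}u(x)$, so $u\in Z(e^\xi)$. Moreover,
$$|J_\xi u-v|\le C|\xi||v|.$$
When $C|\xi|<1$, no nonzero $v\in\ker D(\xi)$ can thus be orthogonal to $J_\xi Z(e^\xi)$. This proves (9).

*The rank argument.* Testing $Du^z=0$ against compactly supported smooth functions describes $Z(z)$ by linear equations whose coefficients are Laurent polynomials in $z$. Choose a minor
$$\mu(z)=\sum_\gamma c_\gamma z^\gamma$$
of this system that is not identically zero and has the largest possible size. (Take $\mu=1$ if the system is zero.) Near any point where $\mu\ne0$, Cramer's rule gives a continuous basis of $Z(z)$.

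By (8), the exponents in
$$\mu(e^{t\xi^0})=\sum_\gamma c_\gamma e^{t\gamma\cdot\xi^0}$$
are distinct, so this entire function of $t$ is not identically zero. Choose a small $t\neq0$ at which it does not vanish, and put $\xi^1=t\xi^0$.

By (9) and lower semicontinuity of matrix rank, every $\xi$ near $\xi^1$ satisfies
$$\dim\ker D(\xi)=\dim J_\xi Z(e^\xi)\ge\dim J_{\xi^1}Z(e^{\xi^1})=\dim\ker D(\xi^1).$$
Points of maximal rank are dense, so $D(\xi^1)$ has maximal rank. By homogeneity, so does $D(\xi^0)$. This proves statement 1.

### Complexes

If a complex has commuting local approximation schemes, the preceding argument shows that every $D^k(\xi)$ has constant rank on $\mathbb C^n\setminus\{0\}$. Exactness at one such $\xi$ then implies exactness at all of them. The converse is Theorem A. ∎

The necessity proof uses piecewise polynomials only through the finite dimension of $\mathcal Q$. The obstruction therefore also applies to macroelements and nonpolynomial shape functions, provided the local spaces repeat periodically on a periodic mesh.
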